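\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem*{remark*}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\epsilon}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\KL}[2]{D\left(#1\,\middle\|\,#2\right)}

\title{Estimating the $\ell_2$ Norm with Multiple Passes:\\ A Tight Space Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
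The \emph{$\ell_2$ estimation problem} asks for a $(1\pm\eps)$-approximation, with failure probability $\delta$, to the squared norm of the frequency vector of a stream of items from $[n]$. One pass and $O(\eps^{-2}\log(1/\delta))$ words suffice, even to track the norm throughout the stream [Chou-Lei-Nakkiran, APPROX 2019]. Matching lower bounds for insertion-only streams were found recently [Braverman-Zamir, STOC 2025; Swartworth-Woodruff-Zhou, 2026], but only for one pass. For a constant number of passes and constant $\delta$, the best lower bound was $\Omega(\eps^{-2}+\log n)$ bits, and it was open whether extra passes help.

We show that $r$ passes over an insertion-only stream of length $n$ require $\Omega(\eps^{-2}\log(1/\delta)\log n/r)$ bits whenever $\eps^{-2}\log(1/\delta)\le n^{0.99}$. This is tight for every $r\le\eps^{-2}\log(1/\delta)$. Up to a constant factor, the best use of several passes is to divide the counters of \textsf{CountSketch} among them. The bound follows from a communication lower bound for players on a path, with any number of rounds.
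\end{abstract}

\section{Introduction}
In the \textit{streaming model}, an algorithm with little memory reads a list of items $a_1,\dots,a_m\in[n]$. The \textit{frequency vector} $f\in\Z^n$ counts the occurrences of each item. The \textit{$\ell_2$ estimation problem} is to approximate $\|f\|_2^2$, the second frequency moment. Alon, Matias, and Szegedy~\cite{AMS96} solved it in logarithmic space, and it has been a benchmark for the model ever since.

An \textit{$r$-pass} algorithm reads the list $r$ times and keeps $S$ bits of memory. It provides \textit{$(\eps,\delta)$-estimation} if on every stream its output $\sigma$ satisfies
\[
\Pr\left[\bigl|\sigma-\|f\|_2^2\bigr|>\eps\|f\|_2^2\right]\le\delta.
\]
Throughout the paper we write
\[
K=\eps^{-2}\log(1/\delta).
\]
One pass with $O(K)$ counters suffices, using either the \textsf{AMS} sketch or \textsf{CountSketch}~\cite{CCF02,TZ04}. Chou, Lei, and Nakkiran~\cite{CLN19} showed that $O(K)$ counters of \textsf{CountSketch} do much more. They track the norm at all times, with error $\eps$ times its final value, and their update time does not depend on $\eps$. We ask whether any space can be saved by giving up all of this. The algorithm answers only at the end, takes unlimited time, and may reread the stream.

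\paragraph{Multiple passes}
For closely related questions, a second pass does save space. Woodruff and Zhou~\cite{WZ21} separated one pass from two for the moments $\|f\|_p^p$ with $p>2$. Green-Maimon and Zamir~\cite{GZ25} did so for $p=2$ when the error is very small. Over a polynomially large universe, two passes compute $\|f\|_2^2$ exactly in $O(m\log\log m)$ bits, while one pass needs $\Omega(m\log m)$ bits. They asked whether there is also a separation in the usual regime $\eps>1/\sqrt m$. The bounds they record there, for constantly many passes and constant $\delta$, are
\[
\Omega(\eps^{-2}+\log m)\qquad\text{and}\qquad O(\eps^{-2}\log(\eps^2m)).
\]
For $\eps=1/\sqrt{\log m}$ the gap is quadratic.

\paragraph{Space lower bounds}
The term $\log m$ goes back to~\cite{AMS96}. The term $\eps^{-2}$ is due to Woodruff~\cite{Woo04} for one pass and to Chakrabarti and Regev~\cite{CR12} for several. When deletions are allowed, the product $K\log m$ is necessary for one pass~\cite{KNW10,JW13}. Braverman et al.~\cite{BGL24} obtained logarithmic multi-pass lower bounds for the coin problem, with consequences for norm estimation under deletions.

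Insertion-only streams were harder to understand. Jayaram and Woodruff~\cite{JW19} showed that players in a network of small diameter can avoid the factor $\log m$, which rules out the usual reductions. Braverman and Zamir~\cite{BZ25} overcame this barrier by placing instances of many different scales in one stream. They proved the tight one-pass bound $\Omega(\eps^{-2}\log(\eps^2m))$. Swartworth, Woodruff, and Zhou~\cite{SWZ26} then extended the one-pass bound to small $\delta$. The hard streams of~\cite{BZ25} end with a question about the earlier items, and the algorithm must be ready for every possible question. This source of hardness disappears with a second pass, which knows the question from the start.

To summarize, the space needed for $\ell_2$ estimation of an insertion-only stream was known for one pass, but not for two.

\paragraph{Our contributions}
We determine the space as a joint function of accuracy, confidence, stream length, and number of passes. Below, $\eps_0>0$ is an absolute constant.

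\begin{theorem}[informal]\label{thm:informal}
Let $\eps\le\eps_0$, $\delta\le1/3$, and $K\le n^{0.99}$. For every $1\le r\le K$, the space complexity of $r$-pass $(\eps,\delta)$-estimation on insertion-only streams of length at most $n$ over $[n]$ is
\[
\Theta\left(\frac{\eps^{-2}\log(1/\delta)\log n}{r}\right)\text{ bits}.
\]
\end{theorem}

The range of $r$ ends where the space becomes a single word. The lower bound holds for all $r$, and its precise form is $rS=\Omega(K\log(\min\{n,m\}/K))$ (Corollary~\ref{cor:stream}). Together with the one-pass algorithm of~\cite{BZ25}, it answers the question of Green-Maimon and Zamir in the negative.

\begin{corollary}
There is a constant $C$ such that, for $C/\sqrt n\le\eps\le\eps_0$ and any constant number of passes, $(\eps,1/3)$-estimation on streams of length at most $n$ over $[n]$ takes $\Theta(\eps^{-2}\log(\eps^2n))$ bits.
\end{corollary}

The upper bound in Theorem~\ref{thm:informal} is routine (Appendix~\ref{sec:CS}). The lower bound is the new result. It also shows that the dependence on the diameter in~\cite{JW19} is necessary, and it gives tight constant-pass bounds for every $\ell_p$ norm with $0<p\le2$ when deletions are allowed.

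The hard stream consists of random noise and hidden items that recur at regular gaps. Each hidden item is switched on or off in each half of the stream, and the norm reveals whether the switches of the two halves have correlation $0$ or $\Theta(\eps)$. By an inequality of Hadar, Liu, Polyanskiy, and Shayevitz~\cite{HLPS19}, this test needs $\Omega(K)$ bits of information about the switches. We show that the algorithm learns only $O(rS/\log(n/K))$ such bits. To notice an item with gap $g$, it must carry information about the noise over distance $g$, and all distances draw on one budget of $O(rS)$ bits. The norm collects a harmonic sum over the gaps, and that sum is the logarithm. Remark~\ref{rmk:differences} compares the argument with earlier ones.

\medskip
Section~\ref{sec:prelim} defines the models and states the inequalities we use. Section~\ref{sec:main} proves the lower bound. Section~\ref{sec:more} treats networks and $\ell_p$ norms, and Section~\ref{sec:conclusion} lists open problems.

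\section{Preliminaries}\label{sec:prelim}
We write $[n]=\{1,\dots,n\}$, and $\log$ has base $2$. Entropy $H$, mutual information $I$, and KL divergence $D$ use the natural logarithm. If $P$ is a distribution and $T$ is a random variable, then $P[T]$ denotes the law of $T$ under $P$. For a vector $A$, the symbol $A_{-w}$ denotes all coordinates except the $w$th.

\subsection{Multi-pass algorithms}
An $r$-pass algorithm with space $S$ has at most $2^S$ memory states between consecutive items. In the lower bound, its transitions may depend arbitrarily on the current item, the position, the pass number, and a read-only random string that is not charged to the memory. The algorithm must be correct on all streams of length at most $m$ over $[n]$.

\subsection{Path protocols}
\begin{definition}[path protocol]
Players $1,\dots,k$ hold lists of items $X_1,\dots,X_k$. For $c\in[k-1]$, edge $c$ joins players $c$ and $c+1$. In each of a fixed number of rounds, every player sends a possibly empty string to each neighbor. The string depends on the player's input, the strings it has received, and public coins. At the end, a designated player outputs an estimate of $\|f\|_2^2$, where $f$ counts the items of all players.

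The \textit{record} $M_c$ lists the strings sent on edge $c$ in every round. The \textit{load} of the edge is the logarithm of the number of possible records, maximized over the coins. The \textit{cost} of the protocol is the sum of the loads.
\end{definition}

If the message lengths are fixed in advance, the load is at most the number of bits sent on the edge. We use two standard properties.

\begin{lemma}\label{lem:rect}
Fix a deterministic path protocol.
\begin{enumerate}
\item[(i)] For $a\le c$, the record $M_a$ is determined by $X_1,\dots,X_c$ and $M_c$.
\item[(ii)] Let a set $E$ of edges cut the path into intervals. Then $(M_c)_{c\in E}=\pi$ if and only if $(X_i)_{i\in J}\in R_J(\pi)$ for every one of these intervals $J$. The set $R_J(\pi)$ depends only on $J$ and on the records that $\pi$ assigns to the edges leaving $J$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), simulate players $1,\dots,c$ using the incoming strings listed in $M_c$. For (ii), let $R_J(\pi)$ be the set of inputs on which the players in $J$, given the incoming strings listed in $\pi$, send the outgoing strings listed in $\pi$. The equivalence follows by induction on the rounds.
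\end{proof}

\subsection{Information inequalities}
We use the chain rule, data processing, and the following two consequences. If $U$ and $V$ are independent, then $I(U;T)\le I(U;T\mid V)$. If $U_1,\dots,U_s$ are independent, then $\sum_jI(U_j;T)\le I(U_1,\dots,U_s;T)$.

Call $A,B\in\{\pm1\}^W$ \textit{$\rho$-correlated} if the pairs $(A_w,B_w)$ are independent and each takes the value $(a,b)$ with probability $(1+\rho ab)/4$. The next lemma is a weaker form of the main inequality of~\cite{HLPS19}, which builds on~\cite{LCV17}.

\begin{lemma}[\cite{HLPS19}]\label{lem:corr}
Let $M$ be generated from $A,B\in\{\pm1\}^W$ by a channel of the form $\Pr[M=\pi\mid A=a,B=b]=\phi_\pi(a)\psi_\pi(b)$, with $\phi_\pi,\psi_\pi\ge0$. Let $P_\rho$ be the joint law when $A,B$ are $\rho$-correlated. For $0\le\rho\le1/4$,
\[
\KL{P_\rho[M]}{P_0[M]}\le9\rho^2\sum_{w=1}^WI(M;A_w,B_w\mid A_{-w},B_{-w}),
\]
where the information is computed under $P_\rho$.
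\end{lemma}

We also need two elementary comparisons.

\begin{lemma}\label{lem:elem}
\begin{enumerate}
\item[(i)] If the support of $Q$ lies in that of $P$, then $\KL{P}{\frac{P+Q}{2}}\le\frac14\KL{Q}{P}$.
\item[(ii)] Suppose that $V$ takes each of its values with probability at least $1/8$, and let $P_v$ be the law of $M$ given $V=v$. For any value $v_0$, we have $I(M;V)\le30\max_v\KL{P_{v_0}}{P_v}$.
\end{enumerate}
\end{lemma}

Both lemmas are proved in Appendix~\ref{sec:ineq}.

\section{$\ell_2$ estimation on a path requires $\Omega(K\log k)$ bits per edge}\label{sec:main}
In this section we prove the communication lower bound and deduce the streaming bound from it.

\begin{theorem}[lower bound on a path]\label{thm:path}
There are absolute constants $c_0,\eps_0>0$ with the following property. Let $0<\eps\le\eps_0$ and $0<\delta\le1/3$. Let $k$ be a positive multiple of $8$, and let $W\ge6Kk^2$ be an integer. Suppose that a $k$-player path protocol provides $(\eps,\delta)$-estimation whenever each player holds $W$ items from a universe of size $kW$. Then its cost is at least $c_0Kk\log k$.
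\end{theorem}

\begin{corollary}\label{cor:stream}
There are absolute constants $c_1,C_1>0$ with the following property. Let $0<\eps\le\eps_0$, $0<\delta\le1/3$, and $N=\min\{n,m\}\ge C_1K$. Every $r$-pass algorithm with space $S$ that provides $(\eps,\delta)$-estimation on insertion-only streams satisfies
\[
rS\ge c_1K\log(N/K).
\]
\end{corollary}
\begin{proof}
Take $C_1=12\cdot8^3$, and let $k$ be the largest multiple of $8$ with $12Kk^3\le N$. Then $k\ge8$ and $N/K<96k^3$, so $\log k=\Omega(\log(N/K))$. Put $W=\lfloor N/k\rfloor\ge6Kk^2$.

The players run the algorithm on the concatenation of their lists by handing its memory state along the path. Between passes, they send the state from player $k$ back to player $1$. Every edge has load at most $2rS$, so Theorem~\ref{thm:path} gives $2rSk\ge c_0Kk\log k$.
\end{proof}

\begin{remark*}
The same simulation covers algorithms that read some passes backwards.
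\end{remark*}

Theorem~\ref{thm:informal} follows from Corollary~\ref{cor:stream} and Appendix~\ref{sec:CS}.

\subsection{Proof of Theorem~\ref{thm:path}}\label{sec:proof}
We begin with the hard distribution $P_\rho$. The input is a $k\times W$ array $X$ with entries in $[k]$. Player $i$ holds row $X_i$, which stands for the items $(w,X_{i,w})$ for $w\in[W]$. Different columns therefore use disjoint sets of items. Put
\[
h=k/8,\qquad G=\lfloor\sqrt h\rfloor,\qquad L=\sum_{g=1}^G\frac1g,\qquad\alpha_g=\frac{g}{kL}\quad(g\in[G]).
\]
Then $\sum_g\alpha_g\le G^2/k\le1/8$. Also $L\ge\max\{1,\frac12\ln h\}$, so $L=\Omega(\log k)$. The columns are sampled independently, each as follows.

\begin{enumerate}
\item \textit{Type.} With probability $\alpha_g$, the column has gap $g$. It then has a uniform shift $s\in[2g]$ and a uniform hidden symbol $u\in[k]$, and its type is $\tau_w=(g,s,u)$. With the remaining probability, which is at least $7/8$, it is \textit{quiet} and $\tau_w=\emptyset$.
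\item \textit{Switches.} Independently of the type, the pair $(A_w,B_w)\in\{\pm1\}^2$ takes the value $(a,b)$ with probability $(1+\rho ab)/4$.
\item \textit{Marked rows.} For a column of type $(g,s,u)$, define
\[
\mathcal L_w=\{i\in(h,3h]:i\equiv s \bmod 2g\},\qquad
\mathcal R_w=\{i\in(5h,7h]:i\equiv s\bmod 2g\}.
\]
For a quiet column, both sets are empty. The rows in $\mathcal L_w$ are marked if $A_w=1$, and the rows in $\mathcal R_w$ are marked if $B_w=1$.
\item \textit{Entries.} The entries are drawn independently. In an unmarked row, $X_{i,w}$ is uniform on $[k]$. In a marked row, it has the law $\nu_u$ that gives $u$ with probability $1/2$ and a uniform symbol otherwise.
\end{enumerate}

Write $Z=(\tau,A,B)$. The players are not told $Z$. Given $Z$, all entries of $X$ are independent. The first lemma says that the norm detects the correlation of the switches.

\begin{lemma}\label{lem:gap}
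Let $\mu_\rho=\E_{P_\rho}\|f\|_2^2$ for $\rho\in[0,1]$. Then $\mu_\rho\le3kW$ and $\mu_\rho-\mu_0\ge\rho kW/2560$. Moreover,
\[
P_\rho\left(\bigl|\|f\|_2^2-\mu_\rho\bigr|>\eps kW\right)\le2\exp(-2\eps^2W/k^2).
\]
\end{lemma}
\begin{proof}
We have $\|f\|_2^2=\sum_wY_w$, where $Y_w$ counts the ordered pairs $(i,i')$ with $X_{i,w}=X_{i',w}$. The $Y_w$ are independent and lie in $[0,k^2]$, so Hoeffding's inequality gives the tail bound.

Given $Z$, two distinct rows of a column agree with probability $1/k$, unless both are marked. In that case they agree with probability $1/k+\kappa$, where $\kappa=(1-1/k)/4\in[1/5,1/4]$. If column $w$ has $n_w$ marked rows, then
\[
\E[Y_w\mid Z]=2k-1+\kappa\,n_w(n_w-1).
\]
For gap $g$, both $|\mathcal L_w|$ and $|\mathcal R_w|$ lie between $h/(2g)$ and $2h/g$. Since $\sum_g\alpha_g/g^2=1/k$, we get
\[
\E\,n_w^2\le\frac{16h^2}{k}=\frac k4,\qquad
\E\bigl[|\mathcal L_w||\mathcal R_w|\bigr]\ge\frac{h^2}{4k}=\frac{k}{256}.
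\]
The first inequality gives $\E Y_w\le3k$. The only term of $n_w(n_w-1)$ whose mean depends on $\rho$ is $2|\mathcal L_w||\mathcal R_w|\mathbf 1[A_w=B_w=1]$, and the event in it has probability $(1+\rho)/4$. Passing from $P_0$ to $P_\rho$ thus raises $\E Y_w$ by at least $\frac15\cdot\frac\rho2\cdot\frac k{256}$.
\end{proof}

Fix a deterministic protocol, and let $M=M_{4h}$ be the record of the middle edge. We measure what $M$ reveals about the switches by
\begin{equation}\label{eq:Phi}
\Phi=\sum_{w=1}^WI(M;A_w,B_w\mid\tau,A_{-w},B_{-w}),
\end{equation}
computed under $P_\rho$. The next two lemmas bound $\Phi$ from both sides. Their proofs are in Section~\ref{sec:key}.

\begin{lemma}\label{lem:lower}
Let $0<\rho\le1/4$ and $\delta\le2^{-8}$. Suppose that an event $\mathcal E$ determined by $M$ satisfies $P_\rho(\mathcal E)\ge1-4\delta$ and $P_0(\mathcal E)\le4\delta$. Then
\[
\Phi\ge\frac{\ln(1/\delta)}{18\rho^2}.
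\]
\end{lemma}

\begin{lemma}\label{lem:upper}
For $0\le\rho\le1/4$, every deterministic path protocol satisfies
\[
\Phi\le\frac{10\cdot\cost}{kL}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:path}]
If $\delta>2^{-8}$, take the median of a constant number of runs to reduce the failure probability to $2^{-8}$. This multiplies the cost by a constant and $K$ by at most $6$. We may therefore assume that $\delta\le2^{-8}$ and $W\ge Kk^2$. Set $\eps_0=2^{-19}$ and $\rho=2^{15}\eps\le1/16$.

By Lemma~\ref{lem:gap}, $\mu_\rho-\mu_0\ge12\eps kW$. Under each of $P_0$ and $P_\rho$, the squared norm is within $\eps kW$ of its mean except with probability $2\delta^2\le\delta$, and it is then at most $4kW$. The estimate is thus within $5\eps kW$ of the mean except with probability $2\delta$. Comparing the estimate with $(\mu_0+\mu_\rho)/2$ gives a test whose two error probabilities sum to at most $4\delta$.

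Fix the coins so that this sum is still at most $4\delta$. Have the designated player send the outcome of the test to everyone, which adds at most $k$ to the cost. The outcome is now determined by $M$. Lemmas~\ref{lem:lower} and~\ref{lem:upper} give
\[
\cost+k\ge\frac{kL\ln(1/\delta)}{180\rho^2},
\]
where $\cost$ is that of the protocol before this last message. The right side is at least $2k$. Hence $\cost\ge kL\ln(1/\delta)/(360\rho^2)=\Omega(Kk\log k)$.
\end{proof}

\subsection{Proof of the two key lemmas}\label{sec:key}
The first lemma comes from treating the two halves of the path as two parties.

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
Condition on $\tau$, whose law does not depend on $\rho$. Given the switches, the two halves of the array are independent. The law of the left half depends only on $A$, and that of the right half depends only on $B$. By Lemma~\ref{lem:rect}(ii) with $E=\{4h\}$, the channel from $(A,B)$ to $M$ has the form required by Lemma~\ref{lem:corr}. Applying that lemma and averaging over $\tau$, convexity of the divergence gives
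\[
\KL{P_\rho[M]}{P_0[M]}\le9\rho^2\Phi.
\]
On the other hand, data processing applied to $\mathcal E$ gives
\[
\KL{P_\rho[M]}{P_0[M]}\ge(1-4\delta)\ln\frac1{4\delta}-\ln2\ge\frac12\ln\frac1\delta,
\]
where the last step uses $\delta\le2^{-8}$.
\end{proof}

For the second lemma, we first show that information carried over different distances comes out of one budget. Call $(i,g)$ \textit{admissible} if $g\ge1$, $i-g\ge1$, and $i+g-1\le k-1$. For such a pair, let
\[
J_{i,g}=\{i-g+1,\dots,i+g-1\},\qquad T_{i,g}=(M_{i-g},M_{i+g-1}).
\]
Thus $T_{i,g}$ consists of the records on the two edges leaving the block $J_{i,g}$ centered at player $i$.

\begin{lemma}\label{lem:distance}
For a deterministic path protocol with independent inputs $X_1,\dots,X_k$,
\[
\sum_{(i,g)\text{ admissible}}I(X_i;T_{i,g})\le2\sum_{c=1}^{k-1}H(M_c).
\]
\end{lemma}
\begin{proof}
Write $a=i-g$ and $c=i+g-1$. By independence and the chain rule,
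\begin{equation}\label{eq:split}
I(X_i;T_{i,g})\le I(X_i;M_a\mid X_{<i})+I(X_i;M_c\mid M_a,X_{<i}).
\end{equation}
Group the first terms by $a$. For fixed $a$, each $i$ occurs at most once, so these terms sum to at most $H(M_a)$ by the chain rule.

Group the second terms by $c$. For fixed $c$, the admissible gaps are $1\le g\le c/2$, with $i=c-g+1$. Put $V_g=(M_{c-2g+1},X_{\le c-g})$. The term with gap $g$ equals
\[
H(M_c\mid V_g)-H(M_c\mid V_g,X_{c-g+1}).
\]
For $g=1$ this is at most $H(M_c\mid V_1)$. For $g\ge2$ we have $c-2g+3\le c-g+1$. By Lemma~\ref{lem:rect}(i), the variable $V_{g-1}=(M_{c-2g+3},X_{\le c-g+1})$ then determines both $V_g$ and $X_{c-g+1}$. So the term is at most $H(M_c\mid V_g)-H(M_c\mid V_{g-1})$. These bounds telescope to at most $H(M_c)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:upper}]
Let $\mathcal I=(h,3h]\cup(5h,7h]$, a set of players. Since $G\le h$, every pair $(i,g)\in\mathcal I\times[G]$ is admissible, and its block lies entirely on one side of the middle edge. Write $\Phi_w$ for the $w$th term of~\eqref{eq:Phi}.

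\medskip\noindent\textit{Step 1: one hidden item.}
Fix $w$ and a value $z$ of $Z_{-w}=(\tau_{-w},A_{-w},B_{-w})$. Let $Q$ be the law of $X$ given $Z_{-w}=z$ and $\tau_w=\emptyset$. Under $Q$, all entries are independent and column $w$ is uniform. For $(i,g)\in\mathcal I\times[G]$ and $u\in[k]$, define
\[
d_{i,g}(u)=\KL{Q[T_{i,g}\mid X_{i,w}=u]}{Q[T_{i,g}]}.
\]

Now fix a type $\tau_w=(g,s,u)$. Let $Q_v$ be the law of $X$ given $z$, this type, and $(A_w,B_w)=v$. It is obtained from $Q$ by changing the law of $X_{i,w}$ to $\nu_u$ for the rows $i$ in a set $\mathcal M_v\subseteq\mathcal L_w\cup\mathcal R_w$. In particular, $Q_{(-1,-1)}=Q$. We claim that
\begin{equation}\label{eq:additive}
\KL{Q[M]}{Q_v[M]}\le\frac14\sum_{i\in\mathcal L_w\cup\mathcal R_w}d_{i,g}(u).
\end{equation}

The blocks $J_{i,g}$ with $i\in\mathcal M_v$ are disjoint, since their centers are at least $2g$ apart. Cut the path at their boundary edges and at the middle edge, and let $T$ be the tuple of records on all cut edges. Each block is one of the resulting intervals. By Lemma~\ref{lem:rect}(ii), the probability of $T=\pi$ is a product over the intervals, under both $Q$ and $Q_v$. Only the factors of the blocks differ. So for every $\pi$ of positive probability,
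\[
\frac{Q_v(T=\pi)}{Q(T=\pi)}=\prod_{i\in\mathcal M_v}\frac{1+\lambda_i}{2},
\qquad
\lambda_i=\frac{Q\bigl(X_{J_{i,g}}\in R_{J_{i,g}}(\pi)\bigm|X_{i,w}=u\bigr)}{Q\bigl(X_{J_{i,g}}\in R_{J_{i,g}}(\pi)\bigr)}.
\]
The number $\lambda_i$ depends only on the value of $T_{i,g}$. Apply Lemma~\ref{lem:rect}(ii) again, cutting only at the two edges leaving $J_{i,g}$. This shows that $\lambda_i$ is the likelihood ratio of $Q[T_{i,g}\mid X_{i,w}=u]$ to $Q[T_{i,g}]$. Lemma~\ref{lem:elem}(i) now gives
\[
\KL{Q[T]}{Q_v[T]}=\sum_{i\in\mathcal M_v}\E_Q\left[-\ln\frac{1+\lambda_i}{2}\right]\le\frac14\sum_{i\in\mathcal M_v}d_{i,g}(u).
\]
Since $M$ is part of $T$, this proves~\eqref{eq:additive}.

Each value of $(A_w,B_w)$ has probability at least $1/8$. By Lemma~\ref{lem:elem}(ii) with $v_0=(-1,-1)$,
\begin{equation}\label{eq:one}
I\bigl(M;A_w,B_w\bigm|Z_{-w}=z,\ \tau_w=(g,s,u)\bigr)\le\frac{15}{2}\sum_{i\in\mathcal L_w\cup\mathcal R_w}d_{i,g}(u).
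\end{equation}
For a quiet column, the corresponding information is zero.

\medskip\noindent\textit{Step 2: averaging over the type.}
The law $Q$ does not depend on $(g,s,u)$, and $X_{i,w}$ is uniform under it. Hence the average of $d_{i,g}(u)$ over $u$ is $I_Q(X_{i,w};T_{i,g})$. Over the random shift, each $i\in\mathcal I$ lies in $\mathcal L_w\cup\mathcal R_w$ with probability $1/(2g)$. The gap probabilities were chosen so that $\alpha_g/(2g)=1/(2kL)$ for every $g$. Averaging~\eqref{eq:one} over the type and over $z$ gives
\[
\Phi_w\le\frac{15}{4kL}\sum_{g\in[G]}\sum_{i\in\mathcal I}\E_z\,I_Q(X_{i,w};T_{i,g}).
\]
Column $w$ is quiet with probability at least $7/8$, independently of $Z_{-w}$. When it is quiet, the law of $X$ given $Z$ is exactly $Q$. Therefore $\E_z\,I_Q(X_{i,w};T_{i,g})\le\frac87I(X_{i,w};T_{i,g}\mid Z)$, and
\[
\Phi_w\le\frac5{kL}\sum_{g\in[G]}\sum_{i\in\mathcal I}I(X_{i,w};T_{i,g}\mid Z).
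\]

\medskip\noindent\textit{Step 3: summing over columns and distances.}
Given $Z$, the entries of $X$ are independent. It follows that $\sum_wI(X_{i,w};T_{i,g}\mid Z)\le I(X_i;T_{i,g}\mid Z)$, and that Lemma~\ref{lem:distance} applies for every value of $Z$. We conclude that
\[
\Phi\le\frac5{kL}\sum_{g\in[G]}\sum_{i\in\mathcal I}I(X_i;T_{i,g}\mid Z)\le\frac{10}{kL}\sum_cH(M_c\mid Z)\le\frac{10\cdot\cost}{kL}.\qedhere
\]
\end{proof}

\begin{remark}\label{rmk:differences}
Several ingredients have precedents. Charging different distances separately is the idea behind the coin problem bound of~\cite{BGW20} and the one-pass bound of~\cite{BZ25}. Lemma~\ref{lem:distance} is a path analogue of the bound on multi-pass information cost in~\cite{BGL24}. Inequality~\eqref{eq:additive} is a form of the cut-and-paste argument for multi-party disjointness~\cite{BJKS04,Jay09,BGM16}, and items held by only a fraction of the players appear in~\cite{KPW21}. Woodruff and Zhang~\cite{WZ12} combined Gap-Hamming with multi-party disjointness at a single scale.

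The new step is to run one correlation test across all scales. In~\cite{BZ25}, the scales share a background with essentially no repeated items, and a final question selects one of them. Here every scale is present at once, and each dyadic range of gaps holds only about a $1/\log k$ share of the hidden mass. The hidden items of any one scale are therefore rare among the noise, so each bit learned about a switch costs $\Omega(\log k)$ bits per edge. The test still needs $\Omega(K)$ such bits, whichever scales they come from. Nothing is concealed until the end, and so rereading does not reduce the total cost.
\end{remark}

\section{Networks and $\ell_p$ norms}\label{sec:more}
We record two further consequences. The first concerns players at the nodes of a tree, with protocols and loads defined as on a path. For constant $\delta$ and inputs of size $N$, Jayaram and Woodruff~\cite{JW19} estimate $\|f\|_2^2$ in any network of diameter $\Delta$ with $O(\eps^{-2}(\log\Delta+\log\log N+\log(1/\eps)))$ bits per edge. The term $\log\Delta$ is necessary on every tree, however many rounds are used.

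\begin{corollary}\label{cor:tree}
Let $\eps\le\eps_0$ and $\delta\le1/3$. Consider a tree of diameter $\Delta\ge7$, and let $N\ge7K(\Delta+1)^3$. Suppose that a protocol on this tree provides $(\eps,\delta)$-estimation whenever the players hold at most $N$ items from $[N]$ in total. Then some edge has load $\Omega(K\log\Delta)$.
\end{corollary}
\begin{proof}
Choose a path in the tree with $k=8\lfloor(\Delta+1)/8\rfloor$ nodes. Give every other node an empty input, and let the nearest node of the path simulate it. Apply Theorem~\ref{thm:path} with $W=\lceil6Kk^2\rceil$, for which $kW\le N$.
\end{proof}

The second concerns \textit{turnstile} streams. Here each update adds an integer, possibly negative, to one coordinate of a vector $x\in\Z^n$. We allow at most $n$ updates, each of absolute value at most $n$.

\begin{corollary}\label{cor:lp}
For every fixed $0<p\le2$ there are $\gamma,\eps_1>0$ such that the following holds for all large $n$. Let $\eps\le\eps_1$, $\delta\le1/3$, and $K\le n^\gamma$. Every $r$-pass turnstile algorithm that estimates $\|x\|_p$ within a factor $1\pm\eps$ with probability $1-\delta$ uses $\Omega(K\log n/r)$ bits.
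\end{corollary}

For constant $r$ this is tight, by taking the median of $O(\log(1/\delta))$ copies of the algorithm of~\cite{KNW10}. It extends the one-pass high-probability bound of~\cite{JW13} to several passes; for constant $\delta$, compare~\cite{BGL24}. The proof uses the standard Gaussian embedding of $\ell_2$ into $\ell_p$ and is given in Appendix~\ref{sec:lp}.

\section{Conclusion}\label{sec:conclusion}
We showed that $\ell_2$ estimation of an insertion-only stream obeys the tradeoff $rS=\Theta(\eps^{-2}\log(1/\delta)\log n)$. In particular, the space that \textsf{CountSketch} uses to track the norm online cannot be reduced by more than a constant factor, even by an algorithm that takes a constant number of passes and answers once.

Our hard streams have two halves with different statistics, so the proof does not cover several passes over a randomly ordered stream. It would be interesting to know whether the same tradeoff holds there. It also remains to find the exact bound when $\delta$ is very small and $K=n^{1-o(1)}$, where our lower bound $K\log(n/K)/r$ and the upper bound $K\log n/r$ differ.

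\appendix

\section{Implementation of \textsf{CountSketch} in $r$ passes}\label{sec:CS}
We show that $O((K/r+1)\log n)$ bits suffice when $m\le n$ and $K\le n$, counting the random seeds. All the tools are standard.

A \textsf{CountSketch} table hashes the items to $b$ counters with random signs, and it returns the sum of the squared counters. With $4$-wise independent hash functions, whose seeds take $O(\log n)$ bits, this estimate has mean $\|f\|_2^2$ and variance at most $2\|f\|_2^4/b$~\cite{CCF02,TZ04}. Call an estimate \textit{good} if it is within a factor $1\pm\eps/10$ of $\|f\|_2^2$. For a suitable $b=O(\eps^{-2})$, it is good with probability at least $0.95$. Among $R=O(\log(1/\delta))$ independent tables, at least $0.9R$ are good with probability $1-\delta$.

List the $Rb=O(K)$ counters table by table, and compute the next $\lceil Rb/r\rceil$ of them in each pass. Draw the seeds of a table when its first counter is reached. Keep them, along with a running sum of squares, until its last counter is finished. This uses $O(K/r+1)$ words at any time.

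When $r$ is large, we cannot afford to store all $R$ estimates and take their median. Instead, round each positive estimate down to a power of $1+\eps/4$, and feed the rounded values to the Misra-Gries algorithm~\cite{MG82} with three counters. That algorithm never overcounts a value and undercounts it by at most $R/4$. The good estimates round to at most two values, so one of these occurs at least $0.45R$ times and ends with a count of at least $0.2R$. A value that comes from no good estimate occurs at most $0.1R$ times. The value with the largest count is therefore a rounded good estimate, and it is within a factor $1\pm\eps$ of $\|f\|_2^2$. This step takes $O(1)$ further words.

\section{Proofs of the information inequalities}\label{sec:ineq}

\subsection{Testing correlation}
We include a proof of the form of the inequality of~\cite{HLPS19} that we use.

\begin{proof}[Proof of Lemma~\ref{lem:corr}]
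All expectations and information quantities are taken under $P_\rho$. The channel is the same under both laws, so the divergence of $P_\rho[A,B,M]$ from $P_0[A,B,M]$ equals $I(A;B)$. Under $P_0$, the vectors $A$ and $B$ are independent given $M$. The divergence of a joint law from any product law is at least its mutual information. The chain rule for divergence therefore gives
\[
\KL{P_\rho[M]}{P_0[M]}\le I(A;B)-I(A;B\mid M).
\]
Put $U_w=(M,A_{<w},B_{>w})$. By the chain rule,
\[
I(A;B\mid M)=\sum_wI(A_w;B\mid M,A_{<w})\ge\sum_wI(A_w;B_w\mid U_w).
\]
Also $I(A;B)=\sum_wI(A_w;B_w)$. It thus suffices to prove, for each $w$, that
\begin{equation}\label{eq:single}
I(A_w;B_w)-I(A_w;B_w\mid U_w)\le9\rho^2I(M;A_w,B_w\mid A_{-w},B_{-w}).
\end{equation}

Let $x=\E[A_w\mid U_w]$ and $y=\E[B_w\mid U_w]$. We use the variational inequality $\KL{P}{Q}\ge\E_P\chi-\ln\E_Qe^\chi$ with $\chi(a,b)=\ln(1+\rho ab)$. Take $P$ to be the law of $(A_w,B_w)$ given $U_w$, and $Q$ to be the product of its marginals. Then $\E_Qe^\chi=1+\rho xy$. Since $\E\chi(A_w,B_w)=I(A_w;B_w)$, the left side of~\eqref{eq:single} is at most
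\[
\E\ln(1+\rho xy)\le\rho\,\E[xy]=\rho\,\E\bigl[\rho-\Cov(A_w,B_w\mid U_w)\bigr].
\]

Given $A_{<w}$ and $B_{>w}$, the variables $A_{>w}$, $B_{<w}$, and the pair $(A_w,B_w)$ are independent. Average $\phi_M$ over the first of these and $\psi_M$ over the second. This shows that the law of $(A_w,B_w)$ given $U_w$ is proportional to $(1+\rho ab)(1+sa)(1+tb)$ for some $s,t\in[-1,1]$. Writing $\zeta=1+\rho st$, direct calculation gives
\[
x=\frac{s+\rho t}{\zeta},\qquad y=\frac{t+\rho s}{\zeta},\qquad
\Cov(A_w,B_w\mid U_w)=\frac{\rho(1-s^2)(1-t^2)}{\zeta^2}.
\]
We have $\zeta^2-(1-s^2)(1-t^2)\le(1+\rho)(s^2+t^2)$ and $\zeta^2(x^2+y^2)\ge(1-\rho)^2(s^2+t^2)$. Hence
\[
\rho-\Cov(A_w,B_w\mid U_w)\le\rho\,\frac{1+\rho}{(1-\rho)^2}(x^2+y^2)\le\frac{20}{9}\rho\,(x^2+y^2).
\]
By Pinsker's inequality and independence of the pairs,
\[
\E x^2\le2I(A_w;U_w)\le2I(M;A_w,B_w\mid A_{-w},B_{-w}).
\]
The same bound holds for $\E y^2$. This proves~\eqref{eq:single}, since $80/9\le9$.
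\end{proof}

\subsection{The elementary comparisons}
\begin{proof}[Proof of Lemma~\ref{lem:elem}]
For (i), let $\lambda=Q/P$, so that $\E_P\lambda=1$. The two divergences are $\E_P\,\xi(\lambda)$ and $\E_P\,\eta(\lambda)$, where
\[
\xi(x)=\frac{x-1}{2}-\ln\frac{1+x}{2},\qquad\eta(x)=x\ln x-x+1.
\]
Both functions and their first derivatives vanish at $1$. Moreover, $\xi''(x)=(1+x)^{-2}\le1/(4x)=\eta''(x)/4$. Thus $\xi\le\eta/4$ on $[0,\infty)$.

For (ii), fix a possible value $\pi$ of $M$. Put $F=\sqrt{P_V(\pi)}$, a function of $V$, and put $s^2=\E F^2=\Pr[M=\pi]$. Then $F\le\sqrt8\,s$ and $\E F\le s$. It follows that
\[
\frac{\E(F^2-s^2)^2}{s^2}\le15\,\E(F-s)^2=30\,s(s-\E F)\le30\Var F\le30\,\E\left(F-\sqrt{P_{v_0}(\pi)}\right)^2.
\]
Sum over $\pi$. The sum of the left sides is at least $I(M;V)$, because KL divergence is at most $\chi^2$ divergence. For the right sides, use $\sum_\pi(\sqrt{P_v(\pi)}-\sqrt{P_{v_0}(\pi)})^2\le\KL{P_{v_0}}{P_v}$.
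\end{proof}

\section{Proof for $\ell_p$ norms}\label{sec:lp}
\begin{proof}[Proof of Corollary~\ref{cor:lp}]
Constants in this proof may depend on $p$. By taking a median of constantly many copies, assume that $\delta\le1/9$. Put
\[
q=\min\{p,1\},\qquad\gamma=q/10,\qquad N=\lfloor n^{2\gamma}\rfloor,\qquad\Lambda=\lfloor\sqrt n\rfloor,\qquad d=\lceil CK\rceil,
\]
where $C$ is a large constant. We construct an $\ell_2$ estimator with the same space and number of passes, for insertion-only streams of length at most $N$ over $[N]$.

Use the read-only random string to draw a $d\times N$ matrix $\Gamma$ of independent standard Gaussians. Let $\Gamma'$ be $\Lambda\Gamma$ with its entries rounded to the nearest integers. When item $j$ arrives, feed the $\ell_p$ algorithm $d$ updates that add column $j$ of $\Gamma'$. There are at most $dN\le n$ updates. All have absolute value at most $n$, except with probability $2dNe^{-n/8}\le\delta$. The final vector is $\Gamma'f$.

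For $f\ne0$, the entries of $\Gamma f/\|f\|_2$ are independent standard Gaussians. Their $p$th absolute powers are subexponential because $p\le2$. By Bernstein's inequality, with probability at least $1-\delta$,
\[
\|\Gamma f\|_p=(1\pm\eps)\,c_pd^{1/p}\|f\|_2,
\]
where $c_p$ is the $L_p$ norm of a standard Gaussian.

Rounding contributes $\|\Gamma'f-\Lambda\Gamma f\|_p\le d^{1/p}N$. The function $\|\cdot\|_p^q$ satisfies the triangle inequality, and $\|f\|_2\ge1$. So rounding changes $\|\Lambda\Gamma f\|_p^q$ by a relative amount $O((N/\Lambda)^q)=O(n^{-3\gamma})$. This is at most $\eps$ for large $n$, since $\eps\ge n^{-\gamma/2}$.

Rescaling and squaring the output therefore gives $(O(\eps),3\delta)$-estimation of $\|f\|_2^2$. For small enough $\eps_1$, Corollary~\ref{cor:stream} applies and yields $rS=\Omega(K\log(N/K))=\Omega(K\log n)$.
\end{proof}

\end{document}
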